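\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsthm, mathtools, url, hyperref}
\usepackage[margin=.95in]{geometry}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{Definition}[subsection]{Definition}
\newtheorem{Notation}[subsection]{Notation}
\newtheorem{Remark}[subsection]{Remark}

\title{Local uniformization of Abhyankar valuations in mixed characteristic}
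\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The local uniformization conjecture predicts that a quasi-excellent integral scheme can be desingularized along every valuation. For Abhyankar valuations it has been proved for varieties over a field by Knaf--Kuhlmann, Temkin and Cutkosky, and for excellent equicharacteristic local domains with algebraically closed residue field by Teissier. In mixed characteristic and dimension at least four, the known results require an algebra of finite type over a discrete valuation ring and restrict the value group and the residue field. We prove the conjecture, in its logarithmic form, for all Abhyankar valuations on all Nagata local domains, and we show that these valuations are defectless. For rank one valuations that become Abhyankar after completion, we determine exactly when uniformization is possible over an arbitrary noetherian local domain. The main step adapts Datta's method of descent from the Henselization.
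\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\fm,\kappa)$ be a noetherian local domain with fraction field $K$. Let $\nu$ be a valuation of $K$ with value group $\Gamma_\nu$ whose ring $(\cO_\nu,\fm_\nu,\kappa_\nu)$ dominates $R$. A \emph{model} of $\nu$ over $R$ is obtained by adjoining finitely many elements of $\cO_\nu$ to $R$ and localizing at the center of $\nu$. The problem of local uniformization asks for a regular model. Zariski introduced it as the local part of resolution of singularities and solved it for varieties of characteristic $0$. The expected general statement, in the logarithmic form given by Temkin \cite[\S 2.1]{Tem23}, is the following.

\begin{Conjecture}
\label{conj:LU}
Let $X$ be a quasi-excellent integral scheme, $D\subsetneq X$ a closed subset and $\nu$ a valuation of the function field of $X$ with a center on $X$. Then there is a cofinal family of blowups $\pi\colon \Bl_Z(X)\to X$ such that, at the center of $\nu$, the scheme $\Bl_Z(X)$ is regular and $\pi^{-1}(D\cup Z)$ is a simple normal crossings divisor.
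\end{Conjecture}

\noindent Write $\rr(\nu)=\dim_{\mathbf Q}(\Gamma_\nu\otimes\mathbf Q)$. Abhyankar's inequality \cite[Thm.\ 1]{Abh56} says that
\[
\rr(\nu)+\trdeg(\kappa_\nu/\kappa)\le \dim R,
\]
and $\nu$ is \emph{Abhyankar on $R$} if equality holds. This class contains the divisorial and the quasi-monomial valuations. It is also the starting point of the approaches to uniformization that proceed by induction on the difference between the two sides \cite{KK09, Tem13}.

Conjecture \ref{conj:LU} holds in residue characteristic $0$ (see \cite{Tem08}), and in dimension at most three by Cossart and Piltant \cite{CP19}. In arbitrary dimension and positive residue characteristic, local uniformization of an Abhyankar valuation is known when
\begin{itemize}
\item $R$ is essentially of finite type over a field $k$ and $\kappa_\nu/k$ is separable, using Kuhlmann's stability theorem \cite[Thm.\ 1.1]{KK05} (see also \cite[\S 5]{Tem13});
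\item $R$ is essentially of finite type over an arbitrary field, using the methods of Zariski and Abhyankar \cite{Cut22};
\item $R$ is excellent, contains a field and has algebraically closed residue field, using deformations of toric varieties \cite{Tei14};
\item $R$ is essentially of finite type over an excellent discrete valuation ring $\cO_v$ that it dominates, $\Gamma_\nu/\Gamma_v$ is torsion-free and $\kappa_\nu/\kappa_v$ is separable \cite[Thm.\ 1.2]{KK05}.
\end{itemize}
The last result, with its restrictions, is the form used in recent work on test ideals in mixed characteristic \cite[Appendix A]{BMP24}. General resolution theorems have been announced \cite{Hu26, Tia26}; nothing below depends on them.

We settle the Abhyankar case of Conjecture \ref{conj:LU} with no restriction on the characteristic, the value group or the residue field. It is enough that $R$ be a Nagata ring, which is weaker than quasi-excellence. Call a model \emph{monomial} if its maximal ideal is generated by elements with $\mathbf Q$-linearly independent values.

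\begin{Theorem}
\label{thm:main}
Let $R$ be a Nagata local domain with fraction field $K$, and let $\nu$ be a valuation of $K$ that dominates $R$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\nu$ is Abhyankar on some model over $R$.
\item[(ii)] $\nu$ has a monomial model over $R$.
\item[(iii)] For every finite set $F\subset\cO_\nu\setminus\{0\}$ there is a regular model $A$ over $R$, with residue field $\kappa_\nu$ and a regular system of parameters $x_1,\dots,x_n$ whose values form a basis of $\Gamma_\nu$, such that each element of $F$ is a unit of $A$ times a monomial in $x_1,\dots,x_n$.
\end{enumerate}
If these conditions hold, then $(K,\nu)$ is a defectless field.
\end{Theorem}

\begin{Corollary}
\label{cor:main}
Conjecture \ref{conj:LU} holds whenever $\nu$ is Abhyankar on the local ring of $X$ at its center.
\end{Corollary}

In rank one we can remove every hypothesis on $R$ and also go beyond Abhyankar valuations. Let $\overline K$ be the completion of $(K,\nu)$. Since $\nu(\fm^i)\to\infty$, the inclusion of $R$ in $\overline K$ extends to a continuous map $\wh R\to\overline K$. Let $\fq_\nu$ be its kernel, the implicit ideal studied in \cite{HOST12}. We say that $\nu$ is \emph{formally Abhyankar} if
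\[
\rr(\nu)+\trdeg(\kappa_\nu/\kappa)=\dim \wh R/\fq_\nu .
\]
Rank one Abhyankar valuations have this property, but for a formally Abhyankar valuation the two sides of Abhyankar's inequality on $R$ can be arbitrarily far apart.

\begin{Theorem}
\label{thm:formal}
Let $R$ be any noetherian local domain, and let $\nu$ be a formally Abhyankar valuation of rank one that dominates $R$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\nu$ has a regular model over $R$.
\item[(ii)] The localization of $\wh R$ at $\fq_\nu$ is regular.
\item[(iii)] For every finite set $F\subset\cO_\nu\setminus\{0\}$ there is a regular model $A$ over $R$, with a regular system of parameters $x_1,\dots,x_n,y_1,\dots,y_h$, such that the $\nu(x_i)$ form a basis of $\Gamma_\nu$ and each element of $F$ is a unit of $A$ times a monomial in $x_1,\dots,x_n$.
\end{enumerate}
\end{Theorem}

\noindent Condition (ii) is automatic if $R$ is quasi-excellent. The closest earlier result is the theorem of Knaf and Kuhlmann on function fields that lie in the completion of an Abhyankar subfield \cite[Thm.\ 1.5]{KK09}. We do not prove Conjecture \ref{conj:LU} for arbitrary valuations.

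In mixed characteristic, Cohen's theorem presents a complete local domain as a finite extension of a regular ring having $p$ as a parameter. If $\nu(p)$ is divisible by $p$ in $\Gamma_\nu$, this extension is wildly ramified, and the extension of valuation rings is usually not essentially of finite type. We get around this with the idea behind Datta's proof of Knaf's conjecture \cite{Dat23}. Datta splits the integral closure into its branches by base change to the Henselization, captures the relevant branch with a finite subalgebra, and descends by faithful flatness. We carry out this approximation over the regular local rings that exhaust the smaller valuation ring. The result is Proposition \ref{prop:ascent}: monomial models ascend along every finite defectless extension, however wild.

Several other ideas are borrowed. Combining the stability theorem with Perron transforms goes back to \cite{KK05}, and a toric description of finite extensions of Abhyankar function fields is given in \cite[\S 5]{Tem13}. Descending a blowup from the completion by making its ideal open is a device used in \cite{Tem08, CP19}. Our induction on rank follows Novacoski--Spivakovsky \cite{NS14} and Temkin \cite{Tem23}.

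Section \ref{sec:conventions} sets up notation. Section \ref{sec:descent} contains the results on Henselization and completion, which involve no valuations. Section \ref{sec:monomial} studies monomial models and their relation to the defect. The theorems are proved in Section \ref{sec:proofs}.

\section{Conventions and basic terminology}
\label{sec:conventions}

Rings are commutative and unital, and valuations are written additively. The Henselization and the completion of a local ring $R$ are $R^h$ and $\wh R$. We often use that $JC\cap B=J$ for every ideal $J$ of $B$ when $B\to C$ is faithfully flat.

Let $\nu$ be a valuation of $K$. For a subring $P\subset\cO_\nu$, let $P_{(\nu)}$ be the localization of $P$ at the \emph{center} $P\cap\fm_\nu$. If $R$ is a noetherian local ring dominated by $\cO_\nu$, a \emph{model of $\nu$ over $R$} is a ring $R[g_1,\dots,g_m]_{(\nu)}$, with $g_i\in\cO_\nu$, whose fraction field is $K$. Here we allow $\Frac(R)\neq K$. A model over a model is again a model.

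Nagata rings are noetherian by convention. Complete noetherian local rings and quasi-excellent rings are Nagata. Algebras essentially of finite type over a Nagata ring are Nagata, and a Nagata local domain has reduced completion \cite[(32.1), (36.4), (36.5)]{Nag62}.

\begin{Lemma}
\label{lem:abh}
Let $\nu$ be Abhyankar on $(R,\fm,\kappa)$, where $\Frac(R)=K$.
\begin{enumerate}
\item $\nu$ is Abhyankar on every model over $R$.
\item Let $\nu_1$ be a coarsening of $\nu$ with center $\fp$ on $R$, and let $\bar\nu$ be the induced valuation of $\kappa_{\nu_1}$. Then $\nu_1$ is Abhyankar on $R_\fp$. If $\kappa(\fp)=\kappa_{\nu_1}$, then $\bar\nu$ is Abhyankar on $R/\fp$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Let $R'$ be a model with residue field $\kappa'$. Abhyankar's inequality on $R'$ and the dimension inequality \cite[Thm.\ 15.5]{Mat89} give
\[
\dim R=\rr(\nu)+\trdeg(\kappa_\nu/\kappa')+\trdeg(\kappa'/\kappa)\le\dim R'+\trdeg(\kappa'/\kappa)\le\dim R,
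\]
so equality holds throughout.

(2) Put $t=\trdeg(\kappa_{\nu_1}/\kappa(\fp))$. In a field extension of transcendence degree $t$, the sum of the rational rank and the residual transcendence degree grows by at most $t$. Abhyankar's inequality on $R_\fp$ and on $R/\fp$ therefore gives
\[
\rr(\nu_1)+t\le\dim R_\fp,\qquad \rr(\bar\nu)+\trdeg(\kappa_\nu/\kappa)-t\le\dim R/\fp .
\]
The left sides add up to $\dim R$ and the right sides to at most $\dim R$. Hence both are equalities.
\end{proof}

If $R$ is universally catenary, the dimension inequality is an equality. Condition (i) of Theorem \ref{thm:main} then just says that $\nu$ is Abhyankar on $R$.

A \emph{positive basis} of a finitely generated totally ordered abelian group $\Gamma$ is a $\mathbf Z$-basis $\sigma$ consisting of positive elements. Let $\langle\sigma\rangle$ be the monoid it generates. The next lemma is the usual substitute for Perron's algorithm.

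\begin{Lemma}[{\cite[Lem.\ 4.2]{KK05}}]
\label{lem:perron}
Every finite subset of $\Gamma_{\ge0}$ is contained in $\langle\sigma\rangle$ for some positive basis $\sigma$.
\end{Lemma}

Thus the monoids $\langle\sigma\rangle$ form a directed system with union $\Gamma_{\ge 0}$. The phrase ``for large $\sigma$'' refers to this system.

\section{Henselization, completion and descent}
\label{sec:descent}

We start from Datta's decomposition of an integral closure.

\begin{Lemma}[{\cite[Lem.\ 3.4 and Prop.\ 3.6]{Dat23}}]
\label{lem:datta}
Let $V$ be an integrally closed local domain with fraction field $K$, and let $D$ be its integral closure in a finite extension $L$ of $K$. Then $V^h$ is an integrally closed domain with fraction field $K^h=K\otimes_VV^h$. The ring $D$ has finitely many maximal ideals $\fm_1,\dots,\fm_s$, and the natural map
\[
D\otimes_VV^h\longrightarrow (D_{\fm_1})^h\times\dots\times(D_{\fm_s})^h
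\]
is an isomorphism.
\end{Lemma}

The following variant of \cite[Cor.\ 3.7]{Dat23} approximates the base ring as well as its integral closure. It also allows subalgebras that are not finite.

\begin{Proposition}
\label{prop:flat}
In the situation of Lemma \ref{lem:datta}, put $W=D_{\fm_1}$. Suppose that $V$ is the directed union of integrally closed local subrings $A_\lambda$, each dominated by $V$ and with fraction field $K$. Then:
\begin{enumerate}
\item $V^h$ is the directed union of the rings $A_\lambda^h$.
\item There are a finite set $S\subset W$ and an index $\lambda_0$ with the following property. If $\lambda\ge\lambda_0$ and $P$ is an $A_\lambda$-subalgebra of $W$ containing $S$, then the subring $P\cdot A_\lambda^h$ of $W^h$ generated by $P$ and $A_\lambda^h$ is flat over $P$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Henselization commutes with filtered colimits of local maps \cite[18.6.14]{EGA}. Each $A_\lambda^h$ is a domain algebraic over $A_\lambda$. The kernel of $A^h_\lambda\to V^h$ meets $A_\lambda$ trivially, so it is zero.

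(2) Let $\eta\in D\otimes_VV^h$ be the idempotent of the factor $W^h$. Inverting the nonzero elements of $V$ in Lemma \ref{lem:datta}, we see that the kernel of the multiplication map $L\otimes_KK^h\to\Frac(W^h)$ is the annihilator of $\eta$. Write $\eta=\sum d_i\otimes a_i$ with $d_i\in D$ and $a_i\in V^h$. Let $S$ be the set of the $d_i$, and choose $\lambda_0$ so that all $a_i$ lie in $A^h_{\lambda_0}$.

Let $\lambda$ and $P$ be as in the statement, and put $Q=P\otimes_{A_\lambda}A_\lambda^h$. Since $A_\lambda^h$ is flat over $A_\lambda$, we have inclusions
\[
Q\subset L\otimes_{A_\lambda}A^h_\lambda=L\otimes_K\Frac(A_\lambda^h)\subset L\otimes_KK^h .
\]
By construction $\eta\in Q$. Hence the kernel of $Q\to W^h$ is $(1-\eta)Q$, and the image $P\cdot A^h_\lambda$ is a direct factor of the flat $P$-algebra $Q$.
\end{proof}

The next two lemmas are standard.

\begin{Lemma}
\label{lem:blowup}
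Let $(R,\fm)$ be a noetherian local domain that is not a field, and let $I\subset\wh R$ be an ideal containing a power of $\fm$. Let $C$ be the local ring of $\Bl_I(\Spec \wh R)$ at a point over the closed point. Then there are a local ring $R'$ of $\Bl_{I\cap R}(\Spec R)$ and a faithfully flat local map of $R$-algebras $R'\to C$ such that $R'/\fm^jR'\cong C/\fm^jC$ for all $j$.
\end{Lemma}

\begin{proof}
We have $I=(I\cap R)\wh R$, and blowing up commutes with flat base change. So the first blowup is the base change of the second along $R\to\wh R$. The projection between them is flat and is an isomorphism modulo each $\fm^j$. Take for $R'$ the local ring at the image of the given point.
\end{proof}

\begin{Lemma}
\label{lem:sum}
Let $A$ be a noetherian local ring with maximal ideal $\fm=(x_1,\dots,x_n)$. Every nonzero $g\in A$ is a finite sum $\sum u_\alpha x^\alpha$, with distinct exponents $\alpha\in\mathbf N^n$ and units $u_\alpha$.
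\end{Lemma}

\begin{proof}
By induction on $N$ we find a set $E\subset\mathbf N^n$ and units $v_\alpha$, for $\alpha\in E$, such that
\[
g\equiv\sum_{\alpha\in E,\ |\alpha|<N}v_\alpha x^\alpha \pmod{\fm^N}\quad\text{for all }N.
\]
The set $E_0$ of minimal elements of $E$ is finite by Dickson's lemma. Put $J=(x^\alpha:\alpha\in E_0)$. Then $g-\sum_{\alpha\in E_0}v_\alpha x^\alpha$ lies in $\bigcap_N(\fm J+\fm^N)$, which is $\fm J$ by Krull's theorem. Absorbing this difference into the coefficients gives the claim.
\end{proof}

\section{Monomial models and the defect}
\label{sec:monomial}

\begin{Definition}
A \emph{monomial model} of a valuation $\nu$ of $K$ is a noetherian local ring $A$ with fraction field $K$, dominated by $\cO_\nu$, whose maximal ideal is generated by elements $x_1,\dots,x_n$ with $\mathbf Q$-linearly independent values. We call the $x_i$ its \emph{parameters}. An element is a \emph{monomial in $A$} if it has the form $ux^\alpha$ with $u\in A^\times$ and $\alpha\in\mathbf N^n$.
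\end{Definition}

Since $n\le\rr(\nu)\le\dim A\le n$, such a ring is regular of dimension $n$, and $\nu$ is Abhyankar on it.

\begin{Notation}
Given $A$, let $\Lambda=\bigoplus\mathbf Z\nu(x_i)$. For $\gamma\in\Lambda$, let $x^\gamma$ be the Laurent monomial in the $x_i$ of value $\gamma$. If $\sigma$ is a positive basis of $\Lambda$ with all $\nu(x_i)\in\langle\sigma\rangle$, put
\[
A_\sigma=A[x^\gamma:\gamma\in\sigma]_{(\nu)} .
\]
\end{Notation}

\begin{Lemma}
\label{lem:toric}
Each $A_\sigma$ is a monomial model with parameters $x^\gamma$, $\gamma\in\sigma$, and with the same residue field as $A$. Every nonzero element of $\cO_\nu$ is a monomial in $A_\sigma$ for large $\sigma$. In particular, $\Gamma_\nu=\Lambda$, the residue field of $A$ is $\kappa_\nu$, and $\cO_\nu$ is the directed union of the $A_\sigma$.
\end{Lemma}

\begin{proof}
Let $J$ be the ideal of $A[x^\gamma:\gamma\in\sigma]$ generated by the $x^\gamma$, $\gamma\in\sigma$. This ring equals $A+J$, and $J$ contains the maximal ideal of $A$. So $J$ is the center of $\nu$, which proves the first assertion.

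Write a nonzero $g\in A$ as in Lemma \ref{lem:sum}. The terms have distinct values. For large $\sigma$, the term of least value divides each of the others in $A_\sigma$, with quotient in the maximal ideal. Thus $g$ is a monomial in $A_\sigma$. It follows that any $g\in K^\times$ is $x^{\nu(g)}$ times a unit of $A_\sigma$ for large $\sigma$. If $\nu(g)\ge0$, we may also assume $\nu(g)\in\langle\sigma\rangle$.
\end{proof}

We will need to present monomial models as local rings of blowups whose exceptional divisor is itself monomial.

\begin{Lemma}
\label{lem:present}
Let $(T,\fm_T)$ be a noetherian local domain with fraction field $K$, and suppose that $\nu$ has a monomial model over $T$. Let $0\ne c\in T$ and let $F\subset\cO_\nu\setminus\{0\}$ be finite. Then there are $0\neq f\in cT$ and $g_1,\dots,g_m\in T$, with $g_i/f\in\cO_\nu$, such that:
\begin{enumerate}
\item $B=T[g_1/f,\dots,g_m/f]_{(\nu)}$ is a monomial model with parameters $z_1,\dots,z_n\in T[g_1/f,\dots,g_m/f]$;
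\item $f$ and the elements of $F$ are monomials in $B$;
\item if $\nu$ has rank one, then $\fm_T\subset z_1\cdots z_nB$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $A=T[g'_1/f_0,\dots,g'_k/f_0]_{(\nu)}$ be a monomial model, with $f_0,g_i'\in T$. After multiplying its parameters by units, we may write them as $x_i=r_i/f_0^{\,j}$ with $r_i\in T$. Take $B=A_\sigma$, with $\sigma$ so large that $c$, $f_0$, the $r_i$ and the elements of $F$ are monomials in $B$. For large $l$, the element $f=(cf_0r_1\cdots r_n)^l$ is a common denominator for the $g_i'/f_0$ and the $x^\gamma$, $\gamma\in\sigma$. This gives (1) and (2).

For (3), fix a positive basis $\sigma_0$ and let $\gamma_0$ be the sum of its elements. If $\sigma_0\subset\langle\sigma\rangle$, then every coordinate of $\gamma_0$ in the basis $\sigma$ is positive, because the change of basis matrix is invertible with nonnegative entries. Since $\nu$ has rank one, there is an $N$ with $N\nu(t)\ge\gamma_0$ for all $t$ in a finite set of nonzero generators of $\fm_T$. Choose $\sigma$ so that, in addition, each $t$ is a monomial in $B$ and $N\nu(t)-\gamma_0\in\langle\sigma\rangle$. Then all exponents of $t$ are positive.
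\end{proof}

Let $L/K$ be finite and let $\omega$ be an extension of $\nu$ to $L$. The Henselizations $\cO_\nu^h\subset\cO^h_\omega$ are valuation rings with the same value groups and residue fields as $\cO_\nu\subset\cO_\omega$. We denote their fraction fields by $K^h\subset L^h$ and keep the letters $\nu,\omega$ for their valuations. The extension $\omega/\nu$ is \emph{defectless} if
\[
[L^h:K^h]=[\Gamma_\omega:\Gamma_\nu][\kappa_\omega:\kappa_\nu],
\]
and $(K,\nu)$ is a \emph{defectless field} if all its finite extensions are defectless. Trivially valued fields, complete discretely valued fields and finite extensions of defectless fields are defectless. We use three further known results.

\begin{Theorem}
\label{thm:defect}
\leavevmode
\begin{enumerate}
\item \textup{(Kuhlmann \cite[Thm.\ 1.1]{Kuh10})} Let $K/k$ be a finitely generated extension of valued fields whose transcendence degree is the sum of the rational rank of the quotient of the value groups and the residual transcendence degree. If $k$ is defectless, so is $K$.
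\item \textup{(\cite[\S 3.6]{BGR84}, \cite[Rem.\ 2.1.3]{Tem13})} A valued field of rank one is defectless if and only if its completion is defectless and separable over it.
\item \textup{(\cite[\S 2]{Kuh10})} If $\nu$ is composed of $\nu_1$ and $\bar\nu$, and both $(K,\nu_1)$ and $(\kappa_{\nu_1},\bar\nu)$ are defectless, then so is $(K,\nu)$.
\end{enumerate}
\end{Theorem}

The next proposition is the main step. It makes no assumption on the rank of $\nu$ or on the finiteness of integral closures.

\begin{Proposition}
\label{prop:ascent}
Let $A$ be a monomial model of a valuation $\nu$ of $K$. Let $L/K$ be finite, and let $\omega$ be an extension of $\nu$ to $L$ such that $\omega/\nu$ is defectless. Then $\omega$ has a monomial model over $A$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:toric} and Proposition \ref{prop:flat}(1), $\cO_\nu^h$ is the directed union of the rings $A_\sigma^h$. We construct a finite $A_\sigma^h$-algebra whose maximal ideal is generated by monomials, and then descend this property.

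\emph{Step 1: expansions.} Put $e=[\Gamma_\omega:\Gamma_\nu]$. The group $\Gamma_\omega$ is free of finite rank, so there is a homomorphism $\gamma\mapsto z^\gamma$ from $\Gamma_\omega$ to $L^\times$ with $\omega(z^\gamma)=\gamma$. Choose a set $\Delta\ni0$ of representatives for $\Gamma_\omega/\Gamma_\nu$. Choose $\theta_1=1,\theta_2,\dots,\theta_d\in\cO_\omega$ lifting a basis of $\kappa_\omega/\kappa_\nu$. For $\gamma=a+b$ with $a\in\Gamma_\nu$ and $b\in\Delta$, set
\[
w_\gamma=x^az^b .
\]
Then $\omega(w_\gamma)=\gamma$, and $w_{\gamma+a'}=x^{a'}w_\gamma$ for $a'\in\Gamma_\nu$.

The value of a $K^h$-linear combination of the $ed$ elements $\theta_jz^b$ is the least value of its terms. Since $\omega/\nu$ is defectless, these elements form a basis of $L^h$ over $K^h$. Each nonzero element of $K^h$ is some $x^a$ times a unit of $\cO_\nu^h$. Hence every nonzero $g\in L^h$ is a finite sum
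\begin{equation}
\label{eq:expansion}
g=\sum u_{j,\delta}\,\theta_jw_\delta,\qquad u_{j,\delta}\in\cO_\nu^h,\quad \delta\ge\omega(g).
\end{equation}

\emph{Step 2: a finite algebra over $A_\sigma^h$.} Let
\[
\tilde\sigma=\{\gamma\in\Gamma_\omega: e\gamma\in\langle\sigma\rangle\},\qquad
M_\sigma=\sum_{j}\sum_{\gamma\in\tilde\sigma}A_\sigma^h\,\theta_jw_\gamma\ \subset\ \cO_\omega^h .
\]
The monoid $\tilde\sigma$ equals $\Pi+\langle\sigma\rangle$, where $\Pi$ is the finite set of elements of $\Gamma_\omega$ whose rational coordinates in the basis $\sigma$ lie in $[0,1)$. So $M_\sigma$ is a finite $A^h_\sigma$-module containing $1$. The monoids $\tilde\sigma$ increase to $\Gamma_{\omega,\ge0}$. By \eqref{eq:expansion}, any given element of $\cO^h_\omega$ lies in $M_\sigma$ for large $\sigma$.

We claim that $M_\sigma$ is a ring for large $\sigma$. Apply \eqref{eq:expansion} to the finitely many products $\theta_i\theta_jz^{b}z^{b'}$ with $b,b'\in\Delta$:
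\[
\theta_i\theta_jz^bz^{b'}=\sum u_{k,\delta}\,\theta_kw_\delta,\qquad \delta\ge b+b'.
\]
Take $\sigma$ so large that all these coefficients lie in $A_\sigma^h$ and all the differences $\delta-b-b'$ lie in $\tilde\sigma$. If $\gamma=a+b$ and $\gamma'=a'+b'$ belong to $\tilde\sigma$, then
\[
(\theta_iw_\gamma)(\theta_jw_{\gamma'})=\sum u_{k,\delta}\,\theta_kw_{\delta+a+a'},
\]
and $\delta+a+a'=\gamma+\gamma'+(\delta-b-b')\in\tilde\sigma$. This proves the claim.

The domain $M_\sigma$ is finite over a Henselian local ring, so it is local, and its maximal ideal is the center of $\omega$. This ideal is generated by the $w_\gamma$ with $\gamma$ in the finite set
\[
G=\sigma\cup(\Pi\setminus\{0\}).
\]
Indeed, modulo these elements, any element of $M_\sigma$ is congruent to some $\sum c_j\theta_j$ with $c_j\in A_\sigma^h$. If it has positive value, then so does each $c_j$, since the residues of the $\theta_j$ are linearly independent. The $c_j$ then lie in the maximal ideal of $A_\sigma^h$, which is generated by the $x^\gamma=w_\gamma$ with $\gamma\in\sigma$.

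\emph{Step 3: descent.} The ring $\cO_\omega$ is a localization of the integral closure of $\cO_\nu$ in $L$ at a maximal ideal. So Proposition \ref{prop:flat}(2) applies with $V=\cO_\nu$ and $W=\cO_\omega$, and provides a finite set $S\subset\cO_\omega$. Enlarge $S$ so that it generates $L$ over $K$ and contains the units $(x^a/z^a)^{\pm1}$ for $a$ in a basis of $\Gamma_\nu$. Fix $\sigma$ so large that Step 2 and Proposition \ref{prop:flat}(2) apply and $S\subset M_\sigma$. Put
\[
P=A_\sigma[S,\ \theta_1,\dots,\theta_d,\ w_\gamma\ (\gamma\in\Pi)]\subset\cO_\omega,\qquad B=P_{(\omega)}.
\]
Then $P\cdot A_\sigma^h=M_\sigma$, so $M_\sigma$ is flat over $P$. Hence the local map $B\to M_\sigma$ is faithfully flat. The $w_\gamma$ with $\gamma\in G$ lie in $B$ and generate the maximal ideal of $M_\sigma$, so they generate the maximal ideal of $B$. By the choice of $S$, each $w_\gamma/z^\gamma$ is a unit of $B$. Thus
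\[
\fm_B=(z^\gamma:\gamma\in G).
\]

Finally, choose a positive basis $\tau$ of $\Gamma_\omega$ with $G\subset\langle\tau\rangle$. Let $J$ be the ideal of $B[z^\gamma:\gamma\in\tau]$ generated by the $z^\gamma$, $\gamma\in\tau$. This ring equals $B+J$, and $\fm_B\subset J$. So $J$ is the center of $\omega$, and the localization at $J$ is a monomial model of $\omega$ over $A$.
\end{proof}

We can now treat complete rings.

\begin{Proposition}
\label{prop:complete}
Let $T$ be a complete noetherian local domain of dimension $n$. Let $\omega$ be a rank one valuation of $L=\Frac(T)$ that dominates $T$, with $\rr(\omega)=n$. Then $(L,\omega)$ is defectless, and $\omega$ has a monomial model over $T$.
\end{Proposition}

\begin{proof}
Choose $t_1,\dots,t_n\in\fm_T$ with $\mathbf Q$-linearly independent values, taking $t_1=p$ if $T$ has mixed characteristic $(0,p)$. Choose $N$ such that all elements of $\fm_T^N$ have value larger than every $\omega(t_i)$. Put $x_1=t_1$. By prime avoidance for cosets \cite[Thm.\ 124]{Kap74}, we may successively choose $x_i\in t_i+\fm_T^N$ outside the minimal primes of $(x_1,\dots,x_{i-1})$. Then $x_1,\dots,x_n$ is a system of parameters with $\omega(x_i)=\omega(t_i)$.

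By Cohen's theorem \cite[\S 29]{Mat89}, $T$ is finite over a subring
\[
A=k[[x_1,\dots,x_n]]\qquad\text{or}\qquad A=\mathcal C[[x_2,\dots,x_n]].
\]
Here $k$ is a coefficient field in equal characteristic, and $\mathcal C$ is a complete discrete valuation ring with uniformizer $p$ in mixed characteristic. Let $\nu$ be the restriction of $\omega$ to $K=\Frac(A)$. Then $A$ is a monomial model of $\nu$.

We show that $(K,\nu)$ is defectless. The subfield $k(x_1,\dots,x_n)$, respectively $\Frac(\mathcal C)(x_2,\dots,x_n)$, is dense in $K$, and it is defectless by Theorem \ref{thm:defect}(1). So the completion $\overline K$ is defectless by Theorem \ref{thm:defect}(2). By the same result it remains to check that $\overline K/K$ is separable. We may assume that $A=k[[x_1,\dots,x_n]]$ has characteristic $p>0$.

Choose a basis $(s_\beta)$ of $k$ over $k^p$, and define $\pi_\beta\colon k\to k$ by $c=\sum_\beta s_\beta\pi_\beta(c)^p$. For $\alpha\in\{0,\dots,p-1\}^n$, define
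\[
\lambda_{\alpha,\beta}\colon A\to A,\qquad \sum_{a} c_ax^a\longmapsto\sum_a\pi_\beta(c_{pa+\alpha})x^a .
\]
These maps are additive and have no common kernel. The value of a power series is the least value of a monomial occurring in it. Therefore
\[
\lambda_{\alpha,\beta}(g^pf)=g\,\lambda_{\alpha,\beta}(f),\qquad p\,\nu(\lambda_{\alpha,\beta}(f))\ge\nu(f)-\nu(x^\alpha).
\]
The maps extend to $K$ by $\lambda_{\alpha,\beta}(f/g^p)=\lambda_{\alpha,\beta}(f)/g$, and then to $\overline K$ by continuity, and both formulas persist.

Let $f_1,\dots,f_m\in K$ be linearly independent over $K^p$. The vectors $(\lambda_{\alpha,\beta}(f_i))_{\alpha,\beta}$ are linearly independent over $K$, so they have a nonzero $m\times m$ minor. They are then independent over $\overline K$, and hence the $f_i$ are independent over $\overline K^{\,p}$. By Mac Lane's criterion, $\overline K/K$ is separable.

Thus $K$ is defectless, and so is its finite extension $L$. By Proposition \ref{prop:ascent}, $\omega$ has a monomial model over $A$. By Lemma \ref{lem:toric} we may enlarge this model to contain the finite $A$-algebra $T$.
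\end{proof}

Let $\nu$ be a rank one valuation of $K=\Frac(R)$ that dominates the noetherian local domain $(R,\fm)$. Put $\fq=\fq_\nu$ and $T=\wh R/\fq$. Then $K\subset\Frac(T)\subset\overline K$. Hence $\nu$ extends to a valuation $\hat\nu$ of $\Frac(T)$ that dominates $T$ and has the same value group and residue field. By definition, $\nu$ is formally Abhyankar exactly when $\hat\nu$ is Abhyankar on $T$. If $\nu$ is Abhyankar on $R$, then Abhyankar's inequality on $T$ forces $\dim T=\dim R$. In that case $\fq$ is a minimal prime and $\hat\nu$ is Abhyankar on $T$.

\begin{Proposition}
\label{prop:descent}
With this notation, suppose that $\wh R_\fq$ is regular of dimension $h$ and that $\hat\nu$ has a monomial model over $T$. Then condition \textup{(iii)} of Theorem \ref{thm:formal} holds, with this value of $h$.
\end{Proposition}

\begin{proof}
Let $F\subset\cO_\nu\setminus\{0\}$ be finite. Let $E\subset R\setminus\{0\}$ be a finite set containing generators of $\fm$ and a numerator and a denominator for each element of $F$. Choose $t_1,\dots,t_h\in\fq$ generating $\fq\wh R_\fq$. Choose $c\in\fm\wh R\setminus\fq$ that kills the kernel of $\wh R\to\wh R_\fq$ and satisfies $c\fq\subset(t_1,\dots,t_h)$.

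Apply Lemma \ref{lem:present} to $T$, the image of $c$ and the set $E\cup F$. We obtain $f\in c\wh R\setminus\fq$ and $g_1,\dots,g_m\in\wh R$ such that $B=T[g_1/f,\dots,g_m/f]_{(\hat\nu)}$ is a monomial model as in that lemma. The map $\wh R_f\to\wh R_\fq$ is injective, so we may work inside the domain $\wh R_\fq$.

\emph{Step 1: lifting $B$.} Put $C_0=\wh R[g_1/f,\dots,g_m/f]$. Let $\fq_0$ be the kernel of the surjection $C_0\to T[g_1/f,\dots,g_m/f]$, and lift the parameters of $B$ to $z_1,\dots,z_n\in C_0$. The ideal $\fq_0$ is finitely generated and $\fq_0\wh R_f=(t_1,\dots,t_h)\wh R_f$. Hence $f^k\fq_0\subset(t_1,\dots,t_h)C_0$ for some $k$.

For $l>k$, put $t_j'=t_j/f^l$ and $C_l=C_0[t'_1,\dots,t_h']$. Then
\begin{equation}
\label{eq:small}
\fq_0\subset f^{\,l-k}(t'_1,\dots,t_h')C_l .
\end{equation}
So $C_l/(t_1',\dots,t_h')=T[g_1/f,\dots,g_m/f]$. Let $C$ be the localization of $C_l$ at the preimage of the center of $\hat\nu$. Its maximal ideal is generated by the $n+h$ elements $z_i,t_j'$. The prime $(t_1',\dots,t_h')$ has localization $\wh R_\fq$ and quotient $B$, so $\dim C\ge n+h$. Thus $C$ is regular of dimension $n+h$.

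\emph{Step 2: lifting monomials.} Let $a\in E\cup\{f\}$, and let $\alpha$ be the exponent of its image in $B$. There are $u_1,u_2\in C_0$, mapping to units of $B$, such that $u_1a-u_2z^\alpha\in\fq_0$.

For $a=f$, \eqref{eq:small} gives $u_1f-u_2z^\alpha\in f\fm_C$. Hence $f$ is a unit of $C$ times $z^\alpha$. All exponents of $f$ are positive, by Lemma \ref{lem:present}(3). We can therefore fix $l$ so large that, for each $a\in E$, the corresponding $z^\alpha$ divides $f^{\,l-k}$ in $C$. Then $u_1a-u_2z^\alpha\in z^\alpha\fm_C$ by \eqref{eq:small}, and $a$ is a unit of $C$ times $z^\alpha$. Applying this to the generators of $\fm$, we get
\[
\fm C\subset z_1\cdots z_nC,\qquad\text{and so}\qquad \fm^N\subset f^lC\ \text{ for some }N.
\]

\emph{Step 3: descent.} Put
\[
I=(f^l,\ f^{l-1}g_1,\dots,f^{l-1}g_m,\ t_1,\dots,t_h)+\fm^N\wh R .
\]
Then $C_l\subset\wh R[I/f^l]\subset C$. So $C$ is a local ring of $\Bl_I(\Spec\wh R)$ at a point over the closed point. Let $R'\to C$ be given by Lemma \ref{lem:blowup}. The composite $R'\to C\to B\subset\cO_{\hat\nu}$ is local and restricts to the inclusion on $R$. Since $R\subset R'\subset K$, it follows that $R'$ is a model of $\nu$ over $R$.

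Choose $x_i,y_j\in R'$ congruent to $z_i,t_j'$ modulo $\fm^2C$. As $\fm^2C\subset(z_1\cdots z_n)^2C$, each $x_i$ is a unit multiple of $z_i$, and the $x_i,y_j$ generate $\fm_C$. By faithful flatness they generate the maximal ideal of $R'$, and $\dim R'=\dim C=n+h$. So they form a regular system of parameters. The values $\nu(x_i)=\hat\nu(z_i)$ form a basis of $\Gamma_\nu$.

For $a\in E$ we have $aC=x^\alpha C$, hence $aR'=x^\alpha R'$. Each element of $F$ is therefore a unit of $R'$ times a Laurent monomial in the $x_i$. Its exponents are the same as in $B$, so they are nonnegative.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:formal}}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication (ii) $\Rightarrow$ (iii) is Lemma \ref{lem:toric}, and (iii) $\Rightarrow$ (i) is clear. Assume (i). We prove (ii), and that $(K,\nu)$ is defectless, by induction on the rank of $\nu$, which is finite. Models over $R$ are Nagata. So we may assume that $\nu$ is Abhyankar on $R$, and by Lemma \ref{lem:abh}(1) we may replace $R$ by any model. If $\nu$ is trivial, then $R=K$ and there is nothing to prove.

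\emph{Rank one.} After adjoining lifts of a transcendence basis of $\kappa_\nu/\kappa$, we have $\dim R=\rr(\nu)$. Then $\fq=\fq_\nu$ is a minimal prime, and Proposition \ref{prop:complete} applies to $T=\wh R/\fq$ and $\hat\nu$. Since $\wh R$ is reduced, $\wh R_\fq=\Frac(T)$ is a field. Proposition \ref{prop:descent}, with $h=0$, gives a monomial model of $\nu$ over $R$.

By Proposition \ref{prop:complete} and Theorem \ref{thm:defect}(2), the completion $\overline K$ of $\Frac(T)$ is defectless and separable over $\Frac(T)$. We claim that $\Frac(T)/K$ is separable as well. Given a finite extension $L/K$, choose a finite $R$-subalgebra $S\subset L$ with fraction field $L$. The ring $S\otimes_R\wh R$ is a product of completions of Nagata local domains, so it is reduced. Its localization $L\otimes_K\Frac(T)$ is then reduced, which proves the claim. Hence $\overline K/K$ is separable, and $K$ is defectless by Theorem \ref{thm:defect}(2).

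\emph{Higher rank.} Decompose $\nu$ into valuations $\nu_1$ and $\bar\nu$ of smaller rank, and let $\fp$ be the center of $\nu_1$ on $R$. By Lemma \ref{lem:abh}(2) and induction, $(K,\nu_1)$ is defectless and $\nu_1$ has a monomial model $R_\fp[g_1,\dots,g_m]_{(\nu_1)}$. If $g_i\notin\cO_\nu$, then $g_i$ is a unit of $\cO_{\nu_1}$, and replacing it by $g_i^{-1}\in\cO_\nu$ does not change this model. After replacing $R$ by $R[g_1,\dots,g_m]_{(\nu)}$, we may thus assume that $R_\fp$ is a monomial model of $\nu_1$. We may take its parameters $y_1,\dots,y_a$ in $R$.

Now $\kappa(\fp)=\kappa_{\nu_1}$ by Lemma \ref{lem:toric}, so $\bar\nu$ is Abhyankar on the Nagata domain $R/\fp$. By induction $(\kappa_{\nu_1},\bar\nu)$ is defectless, and hence $(K,\nu)$ is defectless by Theorem \ref{thm:defect}(3).

Also by induction, $\bar\nu$ has a monomial model $(R/\fp)[\bar q_1,\dots,\bar q_r]_{(\bar\nu)}$. Lift the $\bar q_i$ to $q_i\in R_\fp$. These lifts lie in $\cO_\nu$, which is the preimage of $\cO_{\bar\nu}$ in $\cO_{\nu_1}$. The ring $R[q_1,\dots,q_r]_{(\nu)}$ lies between $R$ and $R_\fp$. Replacing $R$ by it leaves $R_\fp$ unchanged and makes $R/\fp$ a monomial model of $\bar\nu$. Let $x_1,\dots,x_b\in R$ lift the parameters of $R/\fp$.

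Choose $s\in R\setminus\fp$ with $s\fp\subset(y_1,\dots,y_a)R$. The elements $y_i/s$ have positive $\nu_1$-value, so they lie in $\fm_\nu$. In $R[y_1/s,\dots,y_a/s]$, the ideal they generate contains $\fp$. The center of $\nu$ on this ring is therefore generated by
\[
x_1,\dots,x_b,\ y_1/s,\dots,y_a/s .
\]
The values of the $x_i$ form a basis of the convex subgroup $\Gamma_{\bar\nu}$. The values of the $y_i/s$ map to a basis of $\Gamma_\nu/\Gamma_{\bar\nu}=\Gamma_{\nu_1}$. Localizing at the center thus gives a monomial model of $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $R$ be the local ring of $X$ at the center of $\nu$. Let $\mathcal J$ be a nonzero coherent ideal; we find a blowup as in Conjecture \ref{conj:LU} that dominates the blowup of $\mathcal J$.

By Theorem \ref{thm:main}, Lemma \ref{lem:present} applies to $R$. For each of $\mathcal J$ and the ideal of $D$, choose nonzero generators $a_1,\dots,a_r$ of the stalk with $\nu(a_1)$ minimal, and put $a_1$ and the $a_i/a_1$ in $F$. In the resulting model $B$, these two ideals and the ideal $(f,g_1,\dots,g_m)$ are each generated by a monomial. Extend $(f,g_1,\dots,g_m)$ to a coherent ideal $\mathcal I$ on $X$. Then $B$ is the local ring at the center of $\nu$ on the blowup of $\mathcal I$. Since $\mathcal JB$ is principal, the same is true for the blowup of $\mathcal I\mathcal J$. The preimage of $D\cup V(\mathcal I\mathcal J)$ in $\Spec B$ is the zero set of a monomial, as required.
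\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Put $\fq=\fq_\nu$ and $T=\wh R/\fq$. The ring $T$ is Nagata and $\hat\nu$ is Abhyankar on it, so $\hat\nu$ has a monomial model over $T$ by Theorem \ref{thm:main}. Hence (ii) $\Rightarrow$ (iii) follows from Proposition \ref{prop:descent}. Clearly (iii) $\Rightarrow$ (i).

For (i) $\Rightarrow$ (ii), let $R'$ be a regular model, and put $C=R'\otimes_R\wh R$. This ring is noetherian and maps to $\cO_{\hat\nu}$. Let $\mathfrak n$ be the preimage of $\fm_{\hat\nu}$, and let $\fq'\subset\mathfrak n$ be the kernel. Since $C/\fm^jC=R'/\fm^jR'$ for all $j$, the local rings $C_{\mathfrak n}$ and $R'$ have the same completion. So $C_{\mathfrak n}$ is regular, and so is $C_{\fq'}$. The prime $\fq'$ meets $R$ trivially, and $K\otimes_RC=K\otimes_R\wh R$. Therefore $C_{\fq'}=\wh R_\fq$.
\end{proof}

Theorem \ref{thm:main} also describes finite extensions of Abhyankar valuations.

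\begin{Corollary}
Let $\nu$ be Abhyankar on a Nagata local domain $R$ with fraction field $K$, and let $\omega$ be an extension of $\nu$ to a finite extension $L$ of $K$.
\begin{enumerate}
\item Every monomial model $A$ of $\nu$ over $R$ is dominated by a monomial model $B$ of $\omega$ over $A$ in which the parameters of $A$ are monomials. The matrix of exponents has determinant $\pm[\Gamma_\omega:\Gamma_\nu]$.
\item $\cO_\omega$ is essentially of finite type over $\cO_\nu$ if and only if exactly $[\Gamma_\omega:\Gamma_\nu]$ elements of $\Gamma_{\omega,\ge0}$ are smaller than every positive element of $\Gamma_\nu$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The extension $\omega/\nu$ is defectless by Theorem \ref{thm:main}. Part (1) follows from Proposition \ref{prop:ascent} and Lemma \ref{lem:toric}, because the matrix of exponents represents the inclusion $\Gamma_\nu\subset\Gamma_\omega$. By \cite[Thm.\ 1.2]{Dat23}, essential finite generation is equivalent to defectlessness together with the condition in (2).
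\end{proof}

\begin{Remark}
The Nagata hypothesis cannot simply be dropped from Theorem \ref{thm:main}. Let $R$ be a noetherian local domain that is not a field, and let $\fq$ be a prime of $\wh R$ with $\fq\cap R=0$. The normalized blowup of the maximal ideal of $\wh R/\fq$ provides a divisorial valuation that is Abhyankar on $\wh R/\fq$. By continuity, its restriction $\nu$ to $\Frac(R)$ has $\fq_\nu=\fq$ and is formally Abhyankar. Theorem \ref{thm:formal} therefore shows that the generic formal fiber of $R$ is regular if and only if every formally Abhyankar valuation of rank one dominating $R$ has a regular model. In particular, a one-dimensional noetherian local domain with nonreduced completion has an Abhyankar valuation with no regular model.
\end{Remark}

\end{document}
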